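\documentclass[12pt]{amsart}
\usepackage{amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\operatorname{id}}
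\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\flip}{\operatorname{fl}}
\newcommand{\lt}{\operatorname{lt}}

\title[The range of the invariant for $k$-graph algebras]{The range of the invariant for untwisted higher-rank graph $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $k$ we determine which unital stably finite classifiable $C^*$-algebras are Morita
equivalent to the $C^*$-algebra of a $k$-graph. For $k \ge 3$ there are two conditions. A torus of
dimension $k-1$ must act on the trace simplex with $K_0$ dense in the invariant affine functions,
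and the action must have a section whose limit points are mixtures of averages over closed
subgroups. For $k = 2$, the $K_1$-group must also be torsion-free. We deduce that every increase in
rank produces new simple $C^*$-algebras. We show that the condition on sections is exactly the
obstruction to removing a twist, and we exhibit simple twisted $2$-graph algebras which are not
Morita equivalent to an untwisted higher-rank graph algebra of any rank.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, for every $k$, which unital stably finite classifiable $C^*$-algebras
are Morita equivalent to the $C^*$-algebra of a row-finite $k$-graph. The answer,
Theorem~\ref{thm:main}, is almost entirely a statement about traces. First, a torus of dimension
$k-1$ must act on the trace simplex so that $K_0$ has dense image in the invariant affine
functions. Second, it must be possible to select one extreme trace from each orbit so that every
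limit of selected traces is a mixture of averages of selected traces over closed subgroups. We call
such a selection a \emph{tame section}. For $k \ge 3$ nothing more is needed, and for $k = 2$ one
need only add that $K_1$ is torsion-free. Our main application is to the twisted algebras
introduced by Kumjian, Pask and Sims in \cite{KPS3}. These satisfy all of our conditions except
possibly the existence of a tame section, and we show that this one can fail. So the cohomology of
$k$-graphs gives rise to simple $C^*$-algebras which cannot be obtained without it, even up to
Morita equivalence and even if the rank is allowed to grow.

Higher-rank graphs and their $C^*$-algebras were defined by Kumjian and Pask \cite{KP}. A simple
$1$-graph algebra is either AF or purely infinite \cite{KPR}. The question of which finite
$C^*$-algebras occur in higher rank was raised by Pask, Raeburn, R{\o}rdam and Sims \cite{PRRS}.
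Their rank-$2$ Bratteli diagrams yield A$\TT$ algebras whose two $K$-groups have equal rank,
including, up to Morita equivalence, the irrational rotation algebras and the Bunce--Deddens
algebras. They also analysed the traces and the real rank of a subclass of these algebras. Clark,
an Huef and Sims \cite{CaHS} later characterised stable finiteness of simple $k$-graph algebras in
terms of the graph.

The examples given in \cite{KPS3} to motivate twisting include all noncommutative tori. But the
rotation algebras of \cite{PRRS} show that a twist can sometimes be traded for a larger graph, so
it was not clear that twisting gives any new simple algebras. For general \'etale groupoids it
gives no new classifiable ones: Li constructed twisted groupoid models for all classifiable
$C^*$-algebras \cite{Li}, and Ivanov and Raad have recently shown that the twist can be dispensed
with \cite{IR} (see also \cite{ES}, and \cite{Putnam} for earlier models on the Cantor set). Our
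results show that $k$-graphs behave differently.

After fixing notation in Section~\ref{sec:prelims}, we define tame sections and state our main
theorem in Section~\ref{sec:traces}, where we also prove that its conditions are necessary. This
half does not use $\mathcal{Z}$-stability. The section consists of the traces which count fixed
points, and it is tame because the space of subgroups of isotropy groups is compact.

The next four sections prove sufficiency. In Section~\ref{sec:crossed} we show that the crossed
product of an AF algebra by an action of $\ZZ^{k-1}$ which respects matrix units is Morita
equivalent to a $k$-graph algebra. In Section~\ref{sec:models} we construct one such action with
prescribed homology and another with prescribed traces. The latter is where tameness is used. In
Section~\ref{sec:blocks} we cover these two actions by residually finite-dimensional ones, and in
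Section~\ref{sec:realising} we assemble the covers into a simple algebra with the required
invariant. Section~\ref{sec:examples} contains the applications, including two twisted $2$-graph
algebras which cannot be untwisted. The obstruction in the first is the Hopf fibration, and in the
second it is the asymmetry of a measure with three atoms.

Several ingredients are adapted from earlier work. We rely on Neshveyev's description of the traces
on a groupoid algebra \cite{Neshveyev}, and the compactness argument is the one familiar from
invariant random subgroups. The use of point evaluations to force simplicity goes back to Goodearl
\cite{Goodearl} and Dadarlat \cite{Dadarlat}, and the approximation of maps between trace simplices
by homomorphisms to Thomsen \cite{Thomsen}. Proposition~\ref{prp:K-model} is a variant of a
construction of R{\o}rdam \cite{Rordam95}. In Section~\ref{sec:blocks}, the computation of the
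$K$-theory of the covers is in the spirit of \cite{CEL}, and the doubling construction is a form of
Putnam's orbit breaking \cite{Putnam89}.

\section{Preliminaries}\label{sec:prelims}

We use the notation of \cite{KP, KPS3} for $k$-graphs. In particular $|m| = \sum_i m_i$ for
$m \in \NN^k$, and $\one = (1, \dots, 1)$. Throughout, $k \ge 1$, and all $k$-graphs are row-finite
with no sources: $0 < |v\Lambda^m| < \infty$ for all $v \in \Lambda^0$ and $m \in \NN^k$. Allowing
sources gives no further untwisted algebras up to Morita equivalence \cite{Farthing}.

It is convenient to use normalised $\TT$-valued $2$-cocycles $c$ on the category $\Lambda$. By
\cite[\S\S3--5]{KPS4} these give the same second cohomology and the same $C^*$-algebras as the
cubical cocycles of \cite{KPS3}. The algebra $C^*(\Lambda,c)$ is universal for elements $s_\lambda$
such that the $s_v$ ($v \in \Lambda^0$) are mutually orthogonal projections,
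$s_\lambda s_\mu = c(\lambda,\mu)s_{\lambda\mu}$ for composable $\lambda$ and $\mu$,
$s_\lambda^*s_\lambda = s_{s(\lambda)}$, and
$s_v = \sum_{\lambda \in v\Lambda^m} s_\lambda s_\lambda^*$. When $c = 1$ we write $C^*(\Lambda)$.
The gauge action of $z \in \TT^k$ multiplies $s_\lambda$ by $z^{d(\lambda)}$. A gauge-equivariant
homomorphism which is nonzero on each $s_v$ is injective \cite[Corollary~7.7]{KPS4}.

By \cite[\S\S6--7]{KPS4}, $C^*(\Lambda,c)$ is a twisted $C^*$-algebra of the path groupoid
\[
\Gg_\Lambda = \{(\lambda x, d(\lambda) - d(\mu), \mu x) : x \in \Lambda^\infty,\
   s(\lambda) = s(\mu) = r(x)\},
\]
and the twist is trivial if $c = 1$. If $C^*(\Lambda,c)$ is simple then $\Gg_\Lambda$ is minimal;
equivalently, $\Lambda$ is cofinal. We identify the isotropy group at $x$ with
$\Per(x) := \{m \in \ZZ^k : (x,m,x) \in \Gg_\Lambda\}$.

By a \emph{simplex} we mean a nonempty metrisable Choquet simplex $\Delta$. We write
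$\partial\Delta$ for its set of extreme points and $\Aff(\Delta)$ for the space of continuous affine
real-valued functions on it. We write $a \gg 0$ if $a$ is strictly positive. Each $\tau \in \Delta$
is the barycentre of a unique probability measure on $\partial\Delta$, its \emph{boundary measure},
and this measure is a Borel function of $\tau$ \cite[\S\S10--11]{Phelps}. If
$Z \subseteq \partial\Delta$ is compact and nonempty, then its closed convex hull is a face
isomorphic to $\Prob(Z)$, and is a continuous affine retract of $\Delta$ \cite{Alfsen, Lazar}. So
every continuous map from $Z$ to a compact convex set extends to a continuous affine map on
$\Delta$. Actions on simplices are always continuous and affine.

For a unital $C^*$-algebra $A$, we write $T(A)$ for the set of tracial states and
$\rho_A : K_0(A) \to \Aff(T(A))$ for the pairing. The \emph{invariant} of $A$ is
$(K_0(A), [1_A], K_1(A), T(A), \rho_A)$. We call $A$ \emph{classifiable} if it is unital, simple,
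separable, nuclear and $\mathcal{Z}$-stable and satisfies the UCT. Such an algebra is stably finite
if and only if $T(A) \ne \emptyset$. The classification theorem says that classifiable algebras with
isomorphic invariants are isomorphic; see \cite{CGSTW} and the references there. A stably finite
classifiable algebra has real rank zero if and only if $\rho_A$ has dense range
\cite[Theorem~7.2]{Rordam04}.

\section{The traces of a \texorpdfstring{$k$}{k}-graph \texorpdfstring{$C^*$}{C*}-algebra}\label{sec:traces}

In this section we state our main theorem and prove one direction of it. Suppose that a torus $G$
acts on a simplex $\Delta$. There are countably many closed subgroups $H$ of $G$. We write $m_H$ for
the Haar probability measure on $H$, and put $\tau^H := \int z\tau\,dm_H(z)$ for $\tau \in \Delta$.

\begin{dfn}\label{dfn:tame}
A \emph{section} is a Borel set $\Sigma \subseteq \partial\Delta$ which meets each orbit in
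$\partial\Delta$ exactly once. It is \emph{tame} if every $\tau$ in the closure $\overline{\Sigma}$
of $\Sigma$ in $\Delta$ has the form
\begin{equation}\label{eq:tame}
\tau = \sum_H \int_\Sigma \sigma^H \,d\nu_H(\sigma)
\end{equation}
for some positive Borel measures $\nu_H$ on $\Sigma$, indexed by the closed subgroups of $G$, whose
masses sum to $1$.
\end{dfn}

\begin{rmk}\label{rmk:tame}
For the trivial action, $\partial\Delta$ is a tame section. An extreme point of the
form~\eqref{eq:tame} must lie in $\Sigma$. So if $\partial\Delta$ is compact, then the tame sections
are the closed ones; that is, they are the images of the continuous right inverses of
$\partial\Delta \to \partial\Delta/G$.
\end{rmk}

\begin{thm}\label{thm:main}
Let $A$ be a stably finite classifiable $C^*$-algebra and let $k \ge 1$. Then $A$ is Morita
equivalent to $C^*(\Lambda)$ for some $k$-graph $\Lambda$ if and only if there is an action of
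$G = \TT^{k-1}$ on $T(A)$ for which the following hold.
\begin{enumerate}
\item[(R1)] The closure of $\rho_A(K_0(A))$ is the space $\Aff(T(A))^G$ of invariant functions.
\item[(R2)] The action has a tame section.
\item[(R3)] If $k = 2$, then $K_1(A)$ is torsion-free. If $k = 1$, then $K_1(A) = 0$ and $K_0(A)$ is
torsion-free.
\end{enumerate}
In this case $\Lambda$ can be chosen so that $A \cong s_vC^*(\Lambda)s_v$ for a vertex $v$.
\end{thm}

The action need not be faithful. The proof is completed in Section~\ref{sec:realising}.

\begin{rmk}\label{rmk:Morita}
The conditions are Morita invariant. Indeed, the trace simplices of Morita equivalent unital
algebras are two bases of one cone, each cut out by a class in $K_0$. An action satisfying (R1)
extends linearly to the cone and preserves the pairing with $K_0$, so it preserves both bases, and
rescaling carries tame sections to tame sections.

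Also, (R1) determines the orbits in $\partial T(A)$: they are the sets of extreme traces with a
given restriction to $K_0(A)$. For if $\sigma$ and $\tau$ are extreme and agree on $K_0(A)$, then
$\sigma^G = \tau^G$, and uniqueness of boundary measures gives $G\sigma = G\tau$.
\end{rmk}

For the rest of this section we fix a $k$-graph $\Lambda$, a cocycle $c$ and a vertex $v$. We assume
that $C^*(\Lambda,c)$ is simple, and that $A := s_vC^*(\Lambda,c)s_v$ is infinite-dimensional and
has a tracial state. Each $\tau \in T(A)$ extends to a faithful densely defined trace on
$C^*(\Lambda,c)$. We put $X := v\Lambda^\infty$ and write $\Gg$ for the reduction of $\Gg_\Lambda$
to $X$. We let
\[
G := \{z \in \TT^k : z_1 \cdots z_k = 1\} \cong \TT^{k-1}
\]
act on $T(A)$ through the gauge action.

\begin{rmk}\label{rmk:isolated}
Suppose that $\Lambda^\infty$ has an isolated point $x$. The corner determined by $1_{\{x\}}$ is a
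twisted group algebra of $\Per(x)$, and it is simple and infinite-dimensional. So $c \ne 1$, and $A$
is Morita equivalent to a simple noncommutative torus. Thus $A$ has torsion-free $K$-groups, a
unique trace and real rank zero \cite{BKR}, and in particular (R1) holds.
\end{rmk}

\begin{lem}\label{lem:diagonal degree}
Suppose that $\Lambda^\infty$ has no isolated points. If $d(\lambda) - d(\mu)$ is a nonzero multiple
of $\one$, then $\tau(s_\lambda s_\mu^*) = 0$ for all $\tau \in T(A)$.
\end{lem}
\begin{proof}
We may assume that $d(\lambda) - d(\mu) = n\one$ with $n \ge 1$. If $\tau(s_\mu^*s_\lambda) \ne 0$,
then $\lambda = \mu\nu$ with $\tau(s_\nu) \ne 0$, and so $r(\nu) = s(\nu)$. Hence
$\tau(s_{r(\nu)} - s_\nu s_\nu^*) = 0$, and faithfulness gives $r(\nu)\Lambda^{n\one} = \{\nu\}$.
Then $r(\nu)\Lambda^\infty$ is the single point $\nu\nu\cdots$, a contradiction.
\end{proof}

\begin{prop}\label{prp:R1}
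The action of $G$ on $T(A)$ satisfies \textup{(R1)}.
\end{prop}
\begin{proof}
By Remark~\ref{rmk:isolated} we may assume that $\Lambda^\infty$ has no isolated points. Since $G$
is connected, it acts trivially on $K_0(A)$, so $\rho_A$ takes values in $\Aff(T(A))^G$. Every
element of $\Aff(T(A))$ is a uniform limit of linear combinations of the functions
$\tau \mapsto \tau(s_\lambda s_\mu^*)$. Averaging over $G$ kills those with
$d(\lambda) - d(\mu) \notin \ZZ\one$. By Lemma~\ref{lem:diagonal degree} and the trace identity, the
others vanish unless $\lambda = \mu$. So the functions $\rho_A([1_U])$, for $U \subseteq X$ compact
and open, span a dense subspace of $\Aff(T(A))^G$.

It remains to approximate $\frac1n\rho_A([1_U])$ by elements of $\rho_A(K_0(A))$. Fix $N \ge 1$. The
orbits of $\Gg$ are dense and hence infinite. So there are $N$ compact open bisections with a common
nonempty source $V$ and disjoint ranges, and then $\tau(1_V) \le 1/N$ for all $\tau$. By minimality
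we can partition $U$ into finitely many compact open sets which are carried by bisections onto
subsets $V_j$ of $V$. Let $h = \sum_j 1_{V_j}$, so that $\tau(h) = \tau(1_U)$ for all $\tau$. The
function $\lfloor h/n \rfloor \in C(X,\ZZ)$ defines a class in $K_0(A)$, and
$0 \le h/n - \lfloor h/n \rfloor \le 1_V$. So the image of this class is within $1/N$ of
$\frac1n\rho_A([1_U])$.
\end{proof}

\begin{prop}\label{prp:R2}
If $c = 1$, then the action of $G$ on $T(A)$ has a tame section.
\end{prop}
\begin{proof}
We have $A = C^*(\Gg)$. By \cite[Theorem~1.3]{Neshveyev}, the tracial states of $A$ correspond
bijectively to pairs consisting of an invariant probability measure $\mu$ on $X$ and a
$\mu$-measurable conjugation-invariant field of states $\varphi_x$ on the algebras $C^*(\Per(x))$.
The trace associated to such a pair is
$f \mapsto \int \sum_{m \in \Per(x)} f(x,m,x)\varphi_x(m)\,d\mu(x)$. If the trace is extreme, then
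$\mu$ is ergodic. If $\mu$ is ergodic, then $\Per(x)$ is almost everywhere equal to one group
$L_\mu$, and $\varphi_x$ is almost everywhere constant. So the extreme traces are the
\[
\tau_{\mu,\chi}(f) = \int \sum_{m \in L_\mu} \chi(m) f(x,m,x)\,d\mu(x),
\qquad \mu \text{ ergodic},\quad \chi \in \widehat{L_\mu}.
\]
Call a compact open bisection \emph{homogeneous} if the middle coordinate is constant on it. For
$m \in L_\mu$ there is a homogeneous bisection $U$ of degree $m$ with $\tau_{\mu,1}(1_U) > 0$. So
Remark~\ref{rmk:isolated} and Lemma~\ref{lem:diagonal degree} give
$L_\mu \cap \ZZ\one = \{0\}$. Therefore $G \to \widehat{L_\mu}$ is surjective, and
$\Sigma := \{\tau_{\mu,1} : \mu \text{ ergodic}\}$ meets each orbit in $\partial T(A)$ once. It is
Borel, because it consists of the extreme traces which are nonnegative on $1_U$ for all homogeneous
$U$. If $L$ is a subgroup of $L_\mu$ and $H = G \cap L^\perp$, then
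$L_\mu \cap (L + \ZZ\one) = L$, and so
\begin{equation}\label{eq:averages}
(\tau_{\mu,1})^H(f) = \int \sum_{m \in L} f(x,m,x)\,d\mu(x).
\end{equation}

Let $\Omega$ be the set of pairs $(x,L)$ in which $x \in X$ and $L$ is a subgroup of $\Per(x)$. For
$U$ homogeneous of degree $m$, let $f_U$ be the indicator function of
$\{(x,L) : m \in L,\ (x,m,x) \in U\}$. These countably many functions separate points, so they
generate a metrisable topology on $\Omega$. We claim that it is compact. Any sequence has a
subsequence $(x_n,L_n)$ along which $x_n$ converges, say to $x$, and every $f_U$ converges. Let $L$
consist of those $m \in \Per(x)$ such that $m \in L_n$ for large $n$ and
$(x_n,m,x_n) \to (x,m,x)$ in $\Gg$. This is a subgroup, by continuity of the groupoid operations. If
$f_U(x,L) = 1$, then $f_U(x_n,L_n) \to 1$ because $U$ is open. If $f_U(x_n,L_n) \to 1$, then
$f_U(x,L) = 1$ because $U$ is a compact bisection. So $(x_n,L_n) \to (x,L)$, as claimed.

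Now suppose that $\tau_{\mu_n,1} \to \tau$. Let $\tilde\mu_n$ be the image of $\mu_n$ under the Borel
map $x \mapsto (x,\Per(x))$, and let $\tilde\mu \in \Prob(\Omega)$ be a limit point of these
measures. Then $\tau(1_U) = \int f_U\,d\tilde\mu$ for all $U$. Each homogeneous bisection $V$ acts on
the first coordinate of $\Omega$. This gives a homeomorphism between clopen subsets of $\Omega$,
since it pulls $f_U$ back to $f_{V^{-1}UV}$. It preserves each $\tilde\mu_n$, and hence
$\tilde\mu$. There are countably many subgroups of $\ZZ^k$, so
$\tilde\mu = \sum_L \mu_L \otimes \delta_L$, where $\mu_L$ is an invariant measure on $X$ carried by
$\{x : L \subseteq \Per(x)\}$. Almost every ergodic component $\mu$ of $\mu_L$ therefore satisfies
$L \subseteq L_\mu$. Decomposing each $\mu_L$ into ergodic measures and applying~\eqref{eq:averages}
expresses $\tau$ in the form~\eqref{eq:tame}.
\end{proof}

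\begin{prop}\label{prp:R3}
The algebra $A$ satisfies \textup{(R3)}.
\end{prop}
\begin{proof}
If $k = 1$, then $c$ is a coboundary and $A$ is AF by \cite{KPR}. Let $k = 2$. By
Remark~\ref{rmk:isolated} we may assume that $\Lambda^\infty$ has no isolated points. As $\Lambda$
has no $3$-cubes, every cubical $2$-cocycle lifts to a real-valued one. So by \cite{KPS5},
$C^*(\Lambda,c)$ has the same $K$-theory as $C^*(\Lambda)$. Define endomorphisms $D_1, D_2$ of
$\ZZ\Lambda^0$ by $D_iw = w - \sum_{\lambda \in w\Lambda^{e_i}} s(\lambda)$. Evans' theorem
\cite{Evans} gives
\[
K_1(A) \cong \{(x,y) : D_1x + D_2y = 0\}\big/\{(-D_2z, D_1z) : z \in \ZZ\Lambda^0\}.
\]

Suppose that for both $i = 1$ and $i = 2$ there is a cycle of degree $n_ie_i \ne 0$, based at $v_i$
say. As in Lemma~\ref{lem:diagonal degree}, it is the only element of $v_i\Lambda^{n_ie_i}$. Hence
$|v_i\Lambda^{m + n_ie_i}| = |v_i\Lambda^m|$ for all $m$, which forces $|w\Lambda^{e_i}| = 1$ for all
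$w \in s(v_i\Lambda)$. By cofinality there exists $w \in s(v_1\Lambda) \cap s(v_2\Lambda)$. Then
$w\Lambda^\infty$ is a single point, a contradiction.

So we may assume that the first coordinate graph has no cycles. Its $C^*$-algebra is then AF
\cite{KPR}, and has $K$-groups $\coker D_1$ and $\ker D_1$. Thus $\coker D_1$ is torsion-free and
$D_1$ is injective. Since $D_1$ and $D_2$ commute, it follows that $(x,y) \mapsto y$ induces an
embedding of $K_1(A)$ in $\coker D_1$.
\end{proof}

\section{Connection with crossed products}\label{sec:crossed}

From now on $\Gamma = \ZZ^{k-1}$, and $G = \TT^{k-1}$ is its dual. We fix a group of \emph{phases},
which is either $\{1\}$ or $\TT$. Theorem~\ref{thm:main} concerns the first case; we allow the
second for the sake of Section~\ref{sec:examples}.

Consider finite-dimensional $C^*$-algebras with chosen matrix units. A \emph{monomial} is a partial
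isometry whose nonzero matrix entries are phases. The monomials which are projections are the
diagonal projections. A homomorphism is \emph{regular} if it carries monomials to monomials. If a
regular homomorphism is injective, then only monomials are carried to monomials.

\begin{dfn}
A \emph{system} consists of an AF algebra $F = \overline{\bigcup_n F_n}$, where
$F_0 \subseteq F_1 \subseteq \cdots$ are finite-dimensional algebras with chosen matrix units and
regular inclusions, and an action $\alpha$ of $\Gamma$ on $F$ which preserves the set of all
monomials of the $F_n$. It is \emph{untwisted} if the group of phases is $\{1\}$.
\end{dfn}

We may replace $(F_n)$ by a subsequence at will. Finite direct sums and tensor products of systems
are systems, and so are direct limits along injective equivariant maps which preserve monomials. If
$Y$ is a countable $\Gamma$-set, then $c_0(Y)$ and $\Kk(\ell^2Y)$ are systems. We write
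$\Theta_{x,y}$ for the matrix units of $\Kk(\ell^2Y)$, and $u_\gamma$ for the canonical unitary
multipliers of $F \rtimes \Gamma$.

\begin{prop}\label{prp:graph}
Let $F$ be a system and let $p \in F$ be a nonzero diagonal projection. There are a $k$-graph
$\Lambda$, a cocycle $c$ with values in the phases, and an isomorphism of $C^*(\Lambda,c)$ onto a
full corner of $(F \rtimes \Gamma) \otimes \Kk(\ell^2\NN)$ which carries a vertex projection to
$p \otimes \Theta_{0,0}$.
\end{prop}
\begin{proof}
For $m \in \ZZ^k$ let $\bar m \in \Gamma$ consist of its first $k-1$ coordinates, and write
$\alpha_m$ and $u_m$ for $\alpha_{\bar m}$ and $u_{\bar m}$. We may assume that $F_0 = \CC p$ and
that $\alpha_{e_i}(F_n) \subseteq F_{n+1}$ for all $i$ and $n$. Let $V_n$ be the set of simple
summands of $F_n$, and choose a minimal diagonal projection $p_v$ in each $v \in V_n$.

Let $\Lambda$ be the set of triples $\lambda = (v,m,f)$ in which $v \in V_n$ for some $n$,
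$m \in \NN^k$, and $f \le \alpha_m(p_v)$ is a minimal diagonal projection of $F_{n+|m|}$. Put
$r(\lambda) = v$ and $d(\lambda) = m$, and let $s(\lambda) \in V_{n+|m|}$ be the summand containing
$f$. Let $a_\lambda$ be the matrix unit with initial projection $p_{s(\lambda)}$ and final
projection $f$, and define
\[
t_\lambda := u_m^*a_\lambda \otimes \Theta_{n,n+|m|}.
\]
The line $\CC t_\lambda$ determines $\lambda$. If $\mu = (s(\lambda),m',f')$, then
$f'' := \alpha_{m'}(a_\lambda)f'\alpha_{m'}(a_\lambda)^*$ is a minimal diagonal projection, because
$\alpha_{m'}(a_\lambda)$ is a monomial. We define $\lambda\mu := (v,m+m',f'')$. Then
$\alpha_{m'}(a_\lambda)a_\mu = c(\lambda,\mu)a_{\lambda\mu}$ for a phase $c(\lambda,\mu)$, so that
$t_\lambda t_\mu = c(\lambda,\mu)t_{\lambda\mu}$. It follows that $\Lambda$ is a category with
identities $(v,0,p_v)$ and that $c$ is a cocycle. For fixed $v$, $m$ and $m'$, the projections $f''$
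arising from the different pairs $(\lambda,\mu)$ are mutually orthogonal and sum to
$\alpha_{m+m'}(p_v)$. This is the factorisation property. Each $v\Lambda^m$ is finite and nonempty,
$t_\lambda^*t_\lambda = t_{s(\lambda)}$, and
$\sum_{\lambda \in v\Lambda^m} t_\lambda t_\lambda^* = t_v$.

So there is a homomorphism $s_\lambda \mapsto t_\lambda$. The target is graded by
$\Gamma \times \ZZ$, with $t_\lambda$ in degree $(-\bar m,|m|)$, and $m \mapsto (-\bar m,|m|)$ is an
isomorphism of $\ZZ^k$ onto $\Gamma \times \ZZ$. So the homomorphism is gauge-equivariant, and hence
injective. Its image lies in the corner determined by $\sum_v t_v$, which is full.

Finally, fix $v \in V_n$ and $v' \in V_{n'}$. Consider the elements $u_m^*au_{m'}$, where
$m,m' \in \NN^k$, $n + |m| = n' + |m'|$, and $a$ is a matrix unit of $F_{n+|m|}$. These span a dense
subspace of $F \rtimes \Gamma$, since we can increase $m_k$ and $m'_k$ without changing $u_m$ and
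$u_{m'}$. Each
$p_vu_m^*au_{m'}p_{v'} \otimes \Theta_{n,n'} = u_m^*\alpha_m(p_v)a\alpha_{m'}(p_{v'})u_{m'} \otimes \Theta_{n,n'}$
is either zero or of the form $t_\lambda t_\mu^*$. So the image is the whole corner.
\end{proof}

\section{Models for \texorpdfstring{$K$}{K}-theory and for traces}\label{sec:models}

In this section $k \ge 2$. We prescribe the homology and the traces of a system separately, with no
concern for simplicity.

\begin{prop}\label{prp:K-model}
Let $R$ and $G_1$ be countable abelian groups, with $G_1$ torsion-free if $k = 2$. There is an
untwisted system $E$ such that $H_j(\Gamma,K_0(E))$ is $R$ for $j = 0$, is $G_1$ for $j = 1$, and is
zero for $j \ge 2$.
\end{prop}
\begin{proof}
Suppose first that $\Gamma = \ZZ$. Adding $G_1$ to a free resolution of $R$, we obtain a homomorphism
$\partial : L \to L'$ of countable torsion-free groups with kernel $G_1$ and cokernel $R$. Let
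$N = \bigoplus_{n \in \ZZ} N_n$, where $N_n = L$ for $n \ge 1$ and $N_n = L'$ for $n \le 0$. Let $S$
map $N_n$ to $N_{n-1}$ by the identity if $n \ne 1$ and by $\partial$ if $n = 1$. Then
$\ker S \cong G_1$ and $\coker S \cong R$. Choose total orders on $L$ and $L'$, and order $N$ by the
sign of the highest nonzero coordinate. As $1 + S$ preserves that coordinate, it induces an order
automorphism of the totally ordered group $N_\infty = \varinjlim(N, 1+S)$. Since $1 + S$ acts as the
identity on $\ker S$ and $\coker S$, we have $H_0(\ZZ,N_\infty) \cong R$ and
$H_1(\ZZ,N_\infty) \cong G_1$.

By \cite{EHS}, $N_\infty$ is the ordered $K_0$-group of a stable AF algebra $E$, which we present
with regular inclusions. Every homomorphism of finite-dimensional algebras agrees on $K_0$ with a
regular one, and regular homomorphisms which agree on $K_0$ are conjugate by a permutation matrix.
So Elliott's intertwining argument \cite{Elliott} lifts $1 + S$ to an automorphism of $E$ which
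permutes the monomials (cf.\ \cite{Krieger}). Call this system $E(R,G_1)$.

For $k \ge 3$, let each coordinate of $\Gamma$ act on one tensor factor in each summand of
\[
\big(E(R,0) \otimes E(\ZZ,0)^{\otimes(k-2)}\big) \oplus
\big(E(G_1,0) \otimes E(0,\ZZ) \otimes E(\ZZ,0)^{\otimes(k-3)}\big).
\]
The K\"unneth formula for complexes of torsion-free groups gives the result.
\end{proof}

Now let $G$ act on a simplex $\Delta$ with a tame section $\Sigma$. Let $\Aa$ be the space of
complex-valued continuous affine functions on $\Delta$. An \emph{eigenfunction of weight}
$\gamma \in \Gamma$ is a function satisfying $a(z\tau) = z^\gamma a(\tau)$. The eigenfunctions span a
dense subspace of $\Aa$, and the norm of an eigenfunction is its supremum norm on $\Sigma$.

\begin{ntn}
A \emph{factorisation} consists of a finite set $V$, points $\sigma_v \in \Sigma$ for $v \in V$, and
a continuous affine equivariant map $\eta : \Delta \to \Prob(G \times V)$. It determines unital
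positive equivariant maps
\[
\iota : \Aa \to C(G \times V) \quad\text{and}\quad \eta^* : C(G \times V) \to \Aa,
\]
given by $\iota(a)(z,v) = a(z\sigma_v)$ and $\eta^*(f)(\tau) = \int f\,d\eta(\tau)$. Let $\Mm(V)$ be
the convex hull of the measures $m_H \otimes \delta_v$. For a finite set $W \subseteq \Gamma$, define
a seminorm on measures on $G \times V$ by
\[
\|\nu\|_W = \sum_{v \in V}\sum_{\gamma \in W}\Big|\int_{G \times \{v\}} z^\gamma\,d\nu\Big|,
\]
and write $\dist_W$ for the associated distance.
\end{ntn}

\begin{lem}\label{lem:factorisation}
Let $\Ff \subseteq \Aa$ be a finite set of eigenfunctions, let $W \subseteq \Gamma$ be finite and let
$\varepsilon > 0$. There is a factorisation such that
$\sum_{a \in \Ff}\|\eta^*\iota(a) - a\| < \varepsilon$ and
$\dist_W(\eta(\sigma),\Mm(V)) < \varepsilon$ for all $\sigma \in \Sigma$.
\end{lem}
\begin{proof}
To each factorisation associate the function
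\[
f_\eta(\tau) = \sum_{a \in \Ff} |\eta^*\iota(a)(\tau) - a(\tau)| + \dist_W(\eta(\tau),\Mm(V)).
\]
Since $\varepsilon$ is arbitrary, it suffices to make $f_\eta < \varepsilon$ on $\overline{\Sigma}$.
The function $f_\eta$ is continuous and convex, and is bounded by a constant $C$ depending only on
$\Ff$ and $W$. Moreover $f_\eta(\tau^H) \le f_\eta(\tau)$. This is because the value of an
eigenfunction at $\tau^H$ is either its value at $\tau$ or zero, and because convolution by $m_H$
preserves $\Mm(V)$ and does not increase $\|\cdot\|_W$.

Let $r : \partial\Delta \to \Sigma$ send each point to the element of $\Sigma$ in its orbit. Its graph
is Borel, so it is a Borel map. Let $\nu_\tau$ be the image under $r$ of the boundary measure of
$\tau$. If $\tau$ is given by~\eqref{eq:tame}, then $\nu_\tau = \sum_H \nu_H$. So tameness and
Jensen's inequality give
\begin{equation}\label{eq:Jensen}
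f_\eta(\tau) \le \int_\Sigma f_\eta\,d\nu_\tau \quad\text{for all } \tau \in \overline{\Sigma}.
\end{equation}

Factorisations exist, since $\eta$ may be constant with value $m_G \otimes \delta_v$. Given two of
them and $t \in [0,1]$, the factorisation $\eta = t\eta_1 + (1-t)\eta_2$ indexed by
$V_1 \sqcup V_2$ satisfies $f_\eta \le tf_{\eta_1} + (1-t)f_{\eta_2}$. So the functions in
$C(\overline{\Sigma},\RR)$ which dominate some $f_\eta$ form a convex set. Suppose that it misses the
open convex set $\{f : \max f < \varepsilon\}$. The Hahn--Banach theorem then gives a probability
measure $\omega$ on $\overline{\Sigma}$ with $\int f_\eta\,d\omega \ge \varepsilon$ for every
factorisation. By~\eqref{eq:Jensen}, the probability measure $\nu = \int \nu_\tau\,d\omega(\tau)$ on
$\Sigma$ also satisfies $\int f_\eta\,d\nu \ge \varepsilon$ for every factorisation.

Fix $\delta > 0$. The stabiliser of a point is a Borel function of the point, with countably many
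values. So there are finitely many disjoint nonempty compact sets $C_v \subseteq \Sigma$, of total
$\nu$-measure at least $1 - \delta$, such that on $C_v$ the stabiliser is a fixed group $H_v$ and each
$a \in \Ff$ varies by less than $\delta$. Choose $\sigma_v \in C_v$. Since $\Sigma$ is a section, the
compact sets $GC_v \subseteq \partial\Delta$ are disjoint, and $GC_v \cong (G/H_v) \times C_v$. So
\[
z\sigma \mapsto (\delta_z * m_{H_v}) \otimes \delta_v \qquad (z \in G,\ \sigma \in C_v)
\]
is a continuous equivariant map on their union. Extend it to a continuous affine map
$\eta_0 : \Delta \to \Prob(G \times V)$, and put $\eta(\tau) = \int z^{-1}\eta_0(z\tau)\,dm_G(z)$. This
is a factorisation. For $\sigma \in C_v$ we have $\eta(\sigma) = m_{H_v} \otimes \delta_v$, and hence
$\eta^*\iota(a)(\sigma) = a(\sigma_v)$. Thus $\int f_\eta\,d\nu \le (|\Ff| + C)\delta$, which is a
contradiction for small $\delta$.
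\end{proof}

\begin{thm}\label{thm:trace model}
If an action of $G$ on a simplex $\Delta$ has a tame section, then there is a unital untwisted system
$E'$ such that $T(E' \rtimes \Gamma)$, with the dual action, is equivariantly isomorphic to $\Delta$.
\end{thm}
\begin{proof}
Let $W_n$ be finite sets increasing to $\Gamma$, and let $a_1,a_2,\dots$ be eigenfunctions with dense
span in $\Aa$. Choose factorisations $(V_n,\iota_n,\eta_n)$ recursively by applying
Lemma~\ref{lem:factorisation} to $\Ff_n$, $W_n$ and $2^{-n}$. Here $\Ff_n$ consists of
$a_1,\dots,a_n$ and, if $n > 1$, the functions $\eta_{n-1}^*(z^\gamma \otimes 1_{\{v\}})$ for
$\gamma \in W_{n-1}$ and $v \in V_{n-1}$.

Each $m_H$ is a weak$^*$ limit of Haar measures of finite subgroups. So for each $w \in V_{n+1}$ there
is a rational convex combination $\nu_w$ of measures $m_H \otimes \delta_v$, with $H$ finite and with
every $v \in V_n$ occurring, such that $\|\nu_w - \eta_n(\sigma_w)\|_{W_n} < 2^{-n}$. Define
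$\Xi_n : C(G \times V_n) \to C(G \times V_{n+1})$ by
\[
\Xi_n(f)(z,w) = \int f(zz',v)\,d\nu_w(z',v).
\]
If $f$ is an eigenfunction with weight in $W_n$, then our choices give
\[
\|\Xi_n(f) - \iota_{n+1}\eta_n^*(f)\| \le 2^{-n}\|f\|
\quad\text{and}\quad
\|\eta_{n+1}^*\Xi_n(f) - \eta_n^*(f)\| \le 2^{1-n}\|f\|.
\]
By the second estimate the $\eta_n^*$ converge to a unital contractive equivariant map
$\eta^*_\infty : \varinjlim(C(G \times V_n),\Xi_n) \to \Aa$. Its range is dense because
$\eta_\infty^*(\iota_n(a_j)) \to a_j$. Suppose that $f$ is a finite sum of eigenfunctions at some
stage, with images $f_n$ at later stages. The first estimate gives
$\lim\|f_{n+1}\| \le \lim\|\eta_n^*(f_n)\| = \|\eta_\infty^*(f)\|$. So $\eta_\infty^*$ is a unital
isometric isomorphism. Passing to state spaces, we obtain an equivariant isomorphism
$\Delta \cong \varprojlim \Prob(G \times V_n)$.

It remains to realise the $\Xi_n$. We take $E'_n = \bigoplus_{v \in V_n} \Kk(\ell^2X_v)$ for finite
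nonempty $\Gamma$-sets $X_v$, which are single points when $n = 1$. The action is implemented by the
permutation representations $\lt$. So the irreducible representations of $E'_n \rtimes \Gamma$ are
\[
\pi_{z,v} : xu_\gamma \mapsto z^\gamma x_v\lt_\gamma \qquad (z \in G,\ v \in V_n),
\]
and $T(E'_n \rtimes \Gamma) = \Prob(G \times V_n)$. Given finite $\Gamma$-sets $Y_{v,w}$, put
$X_w = \bigsqcup_v X_v \times Y_{v,w}$, and embed $E'_n$ in $E'_{n+1}$ by
$x \mapsto (\bigoplus_v x_v \otimes 1)_w$. This map is unital, regular and equivariant. An orbit
$\Gamma/H^\perp$ in $Y_{v,w}$ contributes $\bigoplus_{z' \in H}\pi_{zz',v}$ to the restriction of
$\pi_{z,w}$. So it contributes the translate by $z$ of $|X_v||H|\,(m_H \otimes \delta_v)$ to the
unnormalised trace. Clearing denominators, we can choose the $Y_{v,w}$ so that the normalised trace of
$\pi_{z,w}$ restricts to the translate of $\nu_w$ by $z$. Then $E' = \varinjlim E'_n$ has the required
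property.
\end{proof}

\begin{rmk}\label{rmk:twisted model}
With phases $\TT$, the same construction realises $\Delta = \Prob(Z)$ for any compact metrisable
$G$-space $Z$, whether or not there is a section. In place of Lemma~\ref{lem:factorisation}, take a
fine partition of unity $(h_v)$ on $Z$ and points $\sigma_v$ in the supports, and put
$\eta^*(f)(y) = \sum_v\int f(z,v)h_v(z^{-1}y)\,dm_G(z)$ for $y \in Z$. Then $\eta^*\iota(a)$ is close
to $a$ by uniform continuity. Approximate $\eta_n(\sigma_w)$ by a rational convex combination $\nu_w$
of point masses, and replace the permutation representations $\ell^2X_v$ and $\ell^2Y_{v,w}$ by
diagonal unitary representations.
\end{rmk}

\section{Building blocks}\label{sec:blocks}

We continue to assume that $k \ge 2$. We first show that every system $E$ is a quotient of one which
has many finite-dimensional representations and whose $K_0$-group is a free $\ZZ\Gamma$-module.

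Arrange that $\alpha_{e_i}(E_n) \subseteq E_{n+1}$ for all $i$ and $n$. A \emph{box} is a set
$S = [a,b] = \{\gamma \in \Gamma : a \le \gamma \le b\}$ with $a \le b$. Let
$E_S := \alpha_a(E_{|b-a|})$, with the transported matrix units. Then
$\alpha_\gamma(E_S) = E_{S+\gamma}$, and if $S \subseteq S'$ then there is a regular inclusion
$E_S \subseteq E_{S'}$. For $x \in E_S$, let $x^S \in \prod_{S'}E_{S'}$ have coordinate $x$ at each box
$S' \supseteq S$ and $0$ elsewhere. Then $x^Sy^{S'} = (xy)^{S''}$, where $S''$ is the smallest box
containing $S \cup S'$. So the closed span $P$ of the elements $x^S$ is a $C^*$-algebra. We call it the
\emph{cover} of $E$, and let $\Gamma$ act by $\alpha_\gamma(x^S) = \alpha_\gamma(x)^{S+\gamma}$.

\begin{lem}\label{lem:cover}
The cover $P$ is a system, and $q(x^S) = x$ defines an equivariant surjection $q : P \to E$. The maps
$x \mapsto x^S$ induce an isomorphism $\bigoplus_S K_0(E_S) \cong K_0(P)$.
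\end{lem}
\begin{proof}
Let $P_S$ be the span of the $x^{S'}$ with $S' \subseteq S$. The restriction homomorphism
$P_S \to \bigoplus_{S' \subseteq S}E_{S'}$ is unitriangular with respect to inclusion of boxes, so it
is an isomorphism. We use it to give $P_S$ matrix units. For $y \in P_S$ and any box $S'$ we have
$y(S') = y(S' \cap S)$, interpreted as $0$ if $S' \cap S$ is empty. So the inclusions among the $P_S$
are regular, and the surjections $y \mapsto y(S)$ are compatible and define $q$. The same triangularity
gives $\bigoplus_{S' \subseteq S}K_0(E_{S'}) \cong K_0(P_S)$, and we pass to the limit.
\end{proof}

The \emph{double} of $E$ is the system
\[
D := \{(x_{ij}) \in M_2(P) : q(x_{12}) = q(x_{21}) = 0\}.
\]
Its finite stages $D \cap M_2(P_S)$ are spanned by matrix units of $M_2(P_S)$. Let $\flip$ be the
automorphism of $D$ which exchanges the two rows and the two columns. Let $\Nn$ be the kernel of the
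map $K_0(D) \to K_0(M_2(P))$.

\begin{lem}\label{lem:double}
As $\ZZ\Gamma$-modules, $\Nn \cong K_0(E)$ and $K_0(D) = \Nn \oplus K_0(P)$, where $P$ is embedded as
the top left corner. The map $\flip_*$ acts as $-1$ on $\Nn$, and $\flip_* - 1$ has range in $\Nn$.
\end{lem}
\begin{proof}
Let $q_j : D \to E$ be the homomorphism $x \mapsto q(x_{jj})$. The top left corner is full in
$\ker q_2$, so $0 \to K_0(P) \to K_0(D) \to K_0(E) \to 0$ is exact. The inclusion of $D$ in $M_2(P)$
splits this sequence on the left, so $(q_2)_*$ restricts to an isomorphism on $\Nn$. As $\flip$ is
implemented by a multiplier of $M_2(P)$, the range of $\flip_* - 1$ lies in $\Nn$. Finally,
$(q_1)_* + (q_2)_*$ factors through $K_0(M_2(P))$, and $q_2 \circ \flip = q_1$. Hence
$\flip_* = -1$ on $\Nn$.
\end{proof}

\begin{ntn}\label{ntn:block}
Fix a system $E$ such that $R := H_0(\Gamma,K_0(E))$ is a torsion group, and let $D$ be its double. Fix
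a unital system $E'$, presented with $E'_0 = \CC1$, and let $P'$ be its cover. Our building block is
\[
F := P' \oplus D \oplus c_0(\Gamma \times \NN).
\]
From now on $q : F \to E'$ denotes the quotient map of $P'$, extended by zero, and $J := \ker q$. Let
$p := 1^{\{0\}} \in P'$. Then $q(p) = 1$, and the translates of $p$ generate $P'$ as an ideal.

Put $\Delta := T(E' \rtimes \Gamma)$ and $\Hh := H_0(\Gamma,K_0(F))$. Let $\Hh_J$ be the image of
$K_0(J)$ in $\Hh$. Define $\rho_0 : \Hh \to \Aff(\Delta)^G$ by $\rho_0([h])(\tau) = \tau(q(h))$; it
vanishes on $\Hh_J$. By a projection \emph{over} an algebra we mean one in a matrix algebra over it.
\end{ntn}

We list some diagonal projections $b_i$ in $F$, and some finite-dimensional representations $\pi_i$ of
$F$, each supported on one of the three summands.
\begin{itemize}
\item For each box $S = [0,b]$ and each simple summand $w$ of $E'_S$, take the projection
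$f^S \in P'$, where $f$ is a minimal diagonal projection of $w$. The corresponding representation is
evaluation at $S$ followed by projection onto $w$.
\item Do the same for $E$, placing the projection in the top left corner of $D$ and applying the
representation entrywise.
\item For each $j \in \NN$, take the point mass at $(0,j)$ and evaluation at $(0,j)$. We call these
indices \emph{isolated}.
\end{itemize}
Enumerate these pairs as $(b_i,\pi_i)_{i \ge 1}$ so that $b_1 = p$, and so that $|b|$ is nondecreasing
within each of the first two families. The representations $\pi_i \circ \alpha_\gamma$ are jointly
faithful. A box has only finitely many translates inside another, so
\[
\hat\pi_i([h]) := \sum_{\gamma \in \Gamma}\rank\pi_i(\alpha_\gamma(h))
\]
defines a homomorphism $\hat\pi_i : \Hh \to \ZZ$.

By Lemmas \ref{lem:cover} and~\ref{lem:double}, $K_0(F)$ is the direct sum of $\Nn$ and the free
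$\ZZ\Gamma$-module on the $b_i$. Writing $b_i$ also for its class, we have
$\Hh = R \oplus \bigoplus_i \ZZ b_i$. By construction,
\[
\hat\pi_i(b_j) = \delta_{i,j} \quad\text{if $j \ge i$, or if either $i$ or $j$ is isolated.}
\]
Let $\Hh_l := R \oplus \ZZ b_1 \oplus \dots \oplus \ZZ b_l$. Then $\hat\pi_1,\dots,\hat\pi_l$ restrict
to a basis of $\Hom(\Hh_l,\ZZ)$. We write $b_1^l,\dots,b_l^l$ for the dual basis of
$\ZZ b_1 \oplus \dots \oplus \ZZ b_l$. If $i$ is isolated, then $b_i^l = b_i$.

\begin{lem}\label{lem:rho0}
With notation as above, the following hold.
\begin{enumerate}
\item\label{it:dense} The rational span of $\rho_0(\Hh)$ is dense in $\Aff(\Delta)^G$.
\item\label{it:Folner} For each $\tau \in \Delta$, the functional $\rho_0(\cdot)(\tau)$ is a pointwise
limit of nonnegative linear combinations of the $\hat\pi_i$.
\item\label{it:positive} If $\rho_0(x) \gg 0$, then $mx \in [p \oplus h] + \Hh_J$ for some $m \ge 1$ and
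some diagonal projection $h$ over $P'$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{it:dense}) Averaging over the dual action shows that every invariant function is approximated by
evaluation at a self-adjoint element of $E'$. The algebra $E'$ is AF, and its projections lift to $P'$.

(\ref{it:Folner}) Let $S = [0,n\one]$, and write the restriction of $\tau$ to $E'_S$ as
$\sum_w t_w\Tr_w$. Consider the corresponding combination of the $\hat\pi_i$, divided by the number
$\#S$ of points in $S$. It vanishes on the classes coming from $D \oplus c_0(\Gamma \times \NN)$. Since
$\tau$ is $\Gamma$-invariant on $E'$, its value at the class of a projection $f^{S'} \in P'$ is
$\tau(f)\,\#\{\gamma : S' + \gamma \subseteq S\}/\#S$. This tends to $\tau(f)$ as $n \to \infty$.

(\ref{it:positive}) Choose $m_0$ with $\rho_0(m_0x - [p]) \gg 0$. Let $y \in K_0(E')$ be the image of a
representative of $m_0x - [p]$. Every invariant tracial state of $E'$ extends to $E' \rtimes \Gamma$,
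and so is strictly positive on $y$. Hence, for $S = [0,n\one]$ with $n$ large, all tracial states of
$E'$ are strictly positive on $y_S := \sum_{\gamma \in S}(\alpha_\gamma)_*(y)$; otherwise a limit of
averages would be an invariant tracial state with $\tau(y) \le 0$. As $E'$ is a unital AF algebra, $y_S$
is positive. So $y_S = q_*[h']$ for a diagonal projection $h'$ over $P'$. Then
$(\#S)m_0x \in (\#S)[p] + [h'] + \Hh_J$.
\end{proof}

We now describe our connecting maps. A \emph{pair} $(h,i)$ consists of a diagonal projection
$h \in F \otimes M_r$, called its \emph{coefficient}, and an index $i$. It determines a homomorphism
\[
\epsilon_{h,i}(y) := \sum_{\gamma \in \Gamma}\alpha_\gamma(h) \otimes \pi_i(\alpha_{-\gamma}(y))
    \otimes \Theta_{\gamma,\gamma}
\]
from $F$ to $F \otimes M_r \otimes \pi_i(F) \otimes \Kk(\ell^2\Gamma)$. This map is equivariant, where
$\Gamma$ acts trivially on the two middle factors. For $N \ge 2$, let $\theta_N$ be the direct sum of
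$N$ copies of the identity on $P' \oplus c_0(\Gamma \times \NN)$, three copies of the identity on $D$,
and two copies of $\flip$. Given a finite list $\Ll$ of pairs, with repetitions allowed, define
\[
\varphi = \varphi_{N,\Ll} := \theta_N \oplus \bigoplus_{(h,i) \in \Ll}\epsilon_{h,i}
   : F \to F \otimes \Kk(\ell^2Y),
\]
where $Y$ is the evident countable $\Gamma$-set. This map is injective and equivariant, and it preserves
monomials. On $\Hh$ it induces
\begin{equation}\label{eq:phi star}
\varphi_* = (\theta_N)_* + \sum_{(h,i) \in \Ll}\hat\pi_i(\cdot)[h].
\end{equation}
By Lemma~\ref{lem:double}, $(\theta_N)_*$ is the identity on $\Nn$ and hence on $R$. It preserves each
$\Hh_l$, and it agrees with multiplication by $N$ modulo $\Hh_J$. The restriction of each $\pi_i$ to $D$
extends to $M_2(P)$, so each $\epsilon_{h,i}$ kills $\Nn$. Thus $\varphi$ induces the identity on $\Nn$.

\section{Realising the invariant}\label{sec:realising}

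The next theorem says that the trace simplex of any unital system can be combined with any
$K$-theory allowed by (R1) and (R3).

\begin{thm}\label{thm:realise}
Let $k \ge 2$, let $E'$ be a unital system, and let $\Delta = T(E' \rtimes \Gamma)$. Let $G_0$ and $G_1$
be countable abelian groups, with $G_1$ torsion-free if $k = 2$. Suppose that
$\rho : G_0 \to \Aff(\Delta)^G$ is a homomorphism with dense range and that $\mathbf{u} \in G_0$
satisfies $\rho(\mathbf{u}) = 1$. Then there are a $k$-graph $\Lambda$, a cocycle $c$ with values in the
phases, and a vertex $v$, such that $C^*(\Lambda,c)$ is simple and $s_vC^*(\Lambda,c)s_v$ is
classifiable with invariant $(G_0,\mathbf{u},G_1,\Delta,\rho)$.
\end{thm}

We need some preparation. Let $R$ be the torsion subgroup of $G_0$, let $E$ be given by
Proposition~\ref{prp:K-model}, and adopt Notation~\ref{ntn:block}. We will form a direct limit along
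maps $\varphi_{N,\Ll}$. The summands $\theta_N$ will carry $R$, $G_1$ and almost all of the trace. The
summands $\epsilon_{h,i}$ will make the limit simple and turn $\Hh$ into $G_0$.

\begin{dfn}
Consider a triple $(l,s,\psi)$ in which $l \ge 1$, $s > 0$, and $\psi : \Hh_l \to G_0$ is a homomorphism
which is the identity on $R$. Its \emph{defect} is
$\delta := \rho\psi - s\rho_0 : \Hh_l \to \Aff(\Delta)^G$. The triple is \emph{admissible} if
$\delta(b_i^l) \gg 0$ for all $i \le l$.
\end{dfn}

We have $\delta = \sum_{i \le l}\hat\pi_i(\cdot)\delta(b_i^l)$. So the defect of an admissible triple is
nonnegative on classes of projections.

\begin{lem}\label{lem:step}
Let $(l,s,\psi)$ be admissible. Let $x \in \Hh_l$ be the class of a projection, let $g \in G_0$ satisfy
$\rho(g) \gg 0$, let $f \in J$ be a diagonal projection, and let $\varepsilon > 0$. Then there are a map
$\varphi = \varphi_{N,\Ll}$ and an admissible triple $(l',s/N,\psi')$, with $l' > l$ and defect
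$\delta'$, such that
\begin{enumerate}
\item\label{it:twice} each pair in $\Ll$ occurs at least twice, and the class of its coefficient lies in
$\Hh_{l'}$;
\item\label{it:full} for each $i \le l$, the invariant ideal of $F$ generated by the coefficients paired
with $i$ contains $P'$, $f$ and the entries of every coefficient in $\Ll$;
\item\label{it:commute} $\psi'\varphi_* = \psi$ on $\Hh_l$, and $\varphi_*$ vanishes on $\ker\psi$;
\item\label{it:onto} $g = \psi'(b_i)$ for some $i \le l'$; and
\item\label{it:small} $\|\delta'(\varphi_*(x))\| < \varepsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Step 1: positive functionals which vanish on $\ker\psi$.} The group $\psi(\Hh_l)/R$ is free of
finite rank. Lift a basis to elements $g_1,\dots,g_t$ of $G_0$, and write
$\psi = \kappa + \sum_{j=1}^t\xi_j(\cdot)g_j$ with $\kappa : \Hh_l \to R$ and $\xi_j : \Hh_l \to \ZZ$.
Then $\kappa$ is the identity on $R$, and $\kappa$ and the $\xi_j$ vanish on $\ker\psi$.

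Let $\Pp \subseteq \Hom(\Hh_l,\ZZ)$ consist of the restrictions of the finite sums
$\sum_i n_i\hat\pi_i$ in which each $n_i \in \{0,2,3,4,\dots\}$ and $n_i \ne 0$ for all $i \le l$. Since
$\hat\pi_1,\dots,\hat\pi_l$ form a basis,
\begin{equation}\label{eq:absorb}
\text{if $\zeta \in \Pp$ and $\xi \in \Hom(\Hh_l,\ZZ)$, then $\xi + M\zeta \in \Pp$ for all large
$M \in \NN$.}
\end{equation}
Let $C \subseteq \Hom(\Hh_l,\RR)$ be the convex cone generated by all the $\hat\pi_i$, and fix
$\tau \in \Delta$. We have
\[
\sum_j\rho(g_j)(\tau)\,\xi_j = s\rho_0(\cdot)(\tau) + \sum_{i \le l}\delta(b_i^l)(\tau)\,\hat\pi_i.
\]
The first term on the right lies in the closure of $C$ by Lemma~\ref{lem:rho0}(\ref{it:Folner}), and the
second lies in the interior of $C$. So their sum lies in the interior, and hence so does some rational
combination $\zeta$ of the $\xi_j$. A rational point of $C$ is a nonnegative rational combination of the
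$\hat\pi_i$. Applying this to $\zeta$ minus a small rational multiple of $\sum_{i \le l}\hat\pi_i$, we
see that a multiple of $\zeta$ lies in $\Pp$. By~\eqref{eq:absorb} there is therefore an integer
combination $\zeta_0$ of the $\xi_j$ such that $\zeta_0$ and $\zeta_j := \zeta_0 + \xi_j$
($1 \le j \le t$) all lie in $\Pp$.

\emph{Step 2: the choice of $N$.} Each $\zeta_j(x)$ is nonnegative. Choose $w \in G_0$ with
$\rho(w) \gg 0$ so small that $\sum_{j=0}^t\zeta_j(x)\|\rho(w)\| < \varepsilon/4$, and that
\[
\psi^\flat := \psi - \sum_{j=0}^t\zeta_j(\cdot)w
\]
still defines an admissible triple $(l,s,\psi^\flat)$. Write
$\psi^\flat = \kappa + \sum_{j=1}^t\xi_j(\cdot)g_j^\flat$, and fix $\varepsilon' > 0$ with
$(t+1)\varepsilon' < \min\rho(w)$. By Lemma~\ref{lem:rho0}(\ref{it:dense}) there are $N \ge 2$ and
$x_j \in \Hh$ with
\begin{equation}\label{eq:approx}
\|(s/N)\rho_0(x_j) - \rho(g_j^\flat)\| < \varepsilon' \qquad (1 \le j \le t).
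\end{equation}
Put $\chi := \sum_j\xi_j(\cdot)x_j$. Then $(s/N)\rho_0 \circ (\chi - N)$ approximates the defect of
$(l,s,\psi^\flat)$. So, by making the approximations close enough, we may assume that
$\rho_0(\chi(b_i^l) - Nb_i^l) \gg 0$ for $i \le l$. Multiplying $N$ and the $x_j$ by a common positive
integer does not affect~\eqref{eq:approx}. By Lemma~\ref{lem:rho0}(\ref{it:positive}) we may therefore
assume that
\[
\chi(b_i^l) - Nb_i^l \in 2[p \oplus h_i] + \Hh_J \qquad (i \le l)
\]
for some diagonal projections $h_i$ over $P'$.

\emph{Step 3: the choice of $\Ll$.} The homomorphism
\[
\beta := \kappa + \chi - (\theta_N)_* - \sum_{i \le l}2\hat\pi_i(\cdot)[p \oplus h_i] - \zeta_0(\cdot)[f]
\]
from $\Hh_l$ to $\Hh$ vanishes on $R$ and takes values in $\Hh_J$. So it is a finite sum
$\sum_a\beta_a(\cdot)[f_a]$, where $\beta_a \in \Hom(\Hh_l,\ZZ)$ and the $f_a$ are diagonal projections
over $J$. Choose $M$ such that every $\beta_a + M\zeta_0$ lies in $\Pp$, and put
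$y := M\sum_a[f_a] \in \Hh_J$. Choose distinct isolated indices $i_0,\dots,i_t,i_*$, larger than $l$,
whose functionals vanish on $y$ and on every $x_j$. Call these indices \emph{special}. In the expression
\[
\sum_{i \le l}2\hat\pi_i(\cdot)[p \oplus h_i] + \zeta_0(\cdot)[f]
  + \sum_a(\beta_a + M\zeta_0)(\cdot)[f_a] + \sum_{j=0}^t\zeta_j(\cdot)b_{i_j},
\]
expand each element of $\Pp$ as in the definition of $\Pp$. Let $\Ll$ be the resulting list of pairs.
Each pair occurs at least twice. Each $i \le l$ is paired with $p \oplus h_i$, whose translates generate
$P'$, and with every coefficient from the last three terms. This gives~(\ref{it:full}).
By~\eqref{eq:phi star},
\begin{equation}\label{eq:phi formula}
\varphi_* = \kappa + \chi + \zeta_0(\cdot)y + \sum_{j=0}^t\zeta_j(\cdot)b_{i_j} \quad\text{on } \Hh_l.
\end{equation}
In particular $\varphi_*$ vanishes on $\ker\psi$.

\emph{Step 4: the choice of $\psi'$.} Take $l'$ larger than the special indices, and such that
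$\Hh_{l'}$ contains the $x_j$ and the classes of all coefficients. Then (\ref{it:twice}) holds. Since
$\rho$ has dense range, for each nonspecial $i \le l'$ we can choose $\psi'(b_i^{l'})$ so that
$\delta'(b_i^{l'})$ is strictly positive and as small as we like. This defines $\psi'$ on the elements of
$\Hh_{l'}$ which are killed by the special functionals. These include the $x_j$, $y$, and
$y' := \kappa(x) + \chi(x) + \zeta_0(x)y$. Put $d_j := g_j^\flat - \psi'(x_j)$. By~\eqref{eq:approx}, and
since $\rho_0(y) = 0$, we can arrange that
\[
\|\rho(d_j)\| < \varepsilon', \qquad \|\rho\psi'(y)\| < \varepsilon', \qquad
\|\delta'(y')\| < \varepsilon/2.
\]
Now set
\[
\psi'(b_{i_*}) := g, \qquad \psi'(b_{i_0}) := w - \psi'(y) - \sum_{j=1}^t d_j, \qquad
\psi'(b_{i_j}) := w + d_j \quad (j \ge 1).
\]
Then (\ref{it:onto}) holds. As $\rho_0$ vanishes on $b_i$ for isolated $i$, we have
$0 \ll \delta'(b_{i_j}) \le 2\rho(w)$ for $0 \le j \le t$. So the new triple is admissible,
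and~\eqref{eq:phi formula} gives~(\ref{it:small}). Finally, using~\eqref{eq:phi formula} and
$\zeta_j - \zeta_0 = \xi_j$,
\[
\psi'\varphi_* = \kappa + \sum_{j=1}^t\xi_j(\cdot)\big(\psi'(x_j) + d_j\big) + \sum_{j=0}^t\zeta_j(\cdot)w
  = \psi^\flat + \sum_{j=0}^t\zeta_j(\cdot)w = \psi
\]
on $\Hh_l$. This completes~(\ref{it:commute}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realise}]
Enumerate the elements $g$ of $G_0$ with $\rho(g) \gg 0$ as $g^{(1)},g^{(2)},\dots$. Let $f_n$ be the
unit of the $n$th finite stage of $D \oplus c_0(\Gamma \times \NN)$. Begin with $l_1 = 1$, $s_1 = 1/2$,
$\psi_1(b_1) = \mathbf{u}$, $\Kk_1 = \CC$ and $p_1 = p$. This triple is admissible, and its defect takes
the value $1/2$ at $[p_1]$.

Suppose that we have an admissible triple $(l_n,s_n,\psi_n)$ with defect $\delta_n$, and a diagonal
projection $p_n \in F \otimes \Kk_n$ with $[p_n] \in \Hh_{l_n}$. Apply Lemma~\ref{lem:step} to $[p_n]$,
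$g^{(n)}$, $f_n$ and $2^{-n-1}$. We obtain a map $\varphi_n : F \to F \otimes \Kk(\ell^2Y_n)$, with first
summand $\theta_{N_n}$, and the next triple. Put $\Kk_{n+1} := \Kk(\ell^2Y_n) \otimes \Kk_n$ and
$p_{n+1} := (\varphi_n \otimes \id)(p_n)$. In this way,
\begin{equation}\label{eq:defects}
0 \le \delta_n([p_n]) \le 2^{-n} \quad\text{and}\quad \psi_n([p_n]) = \mathbf{u} \quad\text{for all } n.
\end{equation}
Let $F_\infty$ be the system $\varinjlim(F \otimes \Kk_n,\varphi_n \otimes \id)$, and let $A$ be the
corner of $F_\infty \rtimes \Gamma$ determined by $p$. By Proposition~\ref{prp:graph}, it suffices to show
that $F_\infty \rtimes \Gamma$ is simple and that $A$ is classifiable with the given invariant.

Put $B := F \rtimes \Gamma$. The action on $\Kk_n$ is implemented by a permutation representation $\lt$.
So $(y \otimes a)u_\gamma \mapsto yu_\gamma \otimes a\lt_\gamma$ identifies
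$B_n := (F \otimes \Kk_n) \rtimes \Gamma$ with $B \otimes \Kk_n$, and the connecting maps become maps on
$B$ tensored with the identity of $\Kk_n$. We regard the $B_n$ as subalgebras of
$F_\infty \rtimes \Gamma$. Then $A$ is the closure of the union of the algebras $A_n := p_nB_np_n$.

\emph{Simplicity.} Let $\Pi_i$ be the representation of $B$ induced from $\pi_i$. The $\Pi_i$ are jointly
faithful because $\Gamma$ is amenable. The unitary multiplier
$\sum_\gamma u_\gamma \otimes 1 \otimes \Theta_{\gamma,\gamma}$ conjugates the map on $B$ induced by
$\epsilon_{h,i}$ to $b \mapsto h \otimes \Pi_i(b)$.

Let $I$ be a nonzero ideal of $F_\infty \rtimes \Gamma$, and write $I \cap B_n = I_n \otimes \Kk_n$. The
identity is a direct summand of $\varphi_n$, so $I_n \subseteq I_{n+1}$. Hence there are $i$ and $n_0$
such that $i \le l_n$ and $\Pi_i(I_n) \ne 0$ for all $n \ge n_0$. For these $n$, every coefficient paired
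with $i$ in $\varphi_n$ lies over $I_{n+1}$. By Lemma~\ref{lem:step}(\ref{it:full}), $I_{n+1}$ contains
$P'$, $f_n$ and the entries of all the coefficients. Thus $\varphi_n \otimes \id$ agrees with
$\theta_{N_n} \otimes \id$ modulo $I$.

Now let $y$ lie in the $m$th finite stage $F_m$ of $F$, and let $a \in \Kk_n$ with $n \ge n_0$. Each
$\theta_N$ maps $F_m$ into matrices over $F_m$. So for every $n' > n$, the element $y \otimes a$ is
congruent modulo $I$ to an element of $F_m \otimes \Kk_{n'}$. For $n' > m$ that algebra lies in $I$. Hence
$I$ contains $F_\infty$, and $F_\infty \rtimes \Gamma$ is simple.

\emph{Classifiability.} Being a full corner of the crossed product of an AF algebra by $\ZZ^{k-1}$, the
algebra $A$ is separable and nuclear and satisfies the UCT. By Lemma~\ref{lem:step}(\ref{it:twice}) and
the definition of $\theta_N$, each $\varphi_n$ is a direct sum of equivariant maps, each repeated at least
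twice. So the commutant of $A_n$ in $A_{n+1}$ contains a unital finite-dimensional subalgebra with no
one-dimensional summand. Thus $A$ is approximately divisible \cite{BKR}, and hence $\mathcal{Z}$-stable
\cite[Theorem~2.3]{TW}.

\emph{$K$-theory.} The module $K_0(F)/\Nn$ is free, each $\varphi_n$ induces the identity on $\Nn$, and
group homology commutes with direct limits. So $H_j(\Gamma,K_0(F_\infty)) \cong H_j(\Gamma,\Nn)$ for
$j \ge 1$. This group is $G_1$ for $j = 1$ and zero for $j \ge 2$. Kasparov's spectral sequence
$H_j(\Gamma,K_*(F_\infty)) \Rightarrow K_*(F_\infty \rtimes \Gamma)$ (see \cite[6.10]{Kasparov} and
\cite{Evans}) therefore gives
\[
K_1(A) \cong G_1 \quad\text{and}\quad
K_0(A) \cong H_0(\Gamma,K_0(F_\infty)) = \varinjlim(\Hh,(\varphi_n)_*).
\]
The second isomorphism is induced by the inclusion of $F_\infty$ in its crossed product.

An element of the $n$th copy of $\Hh$ lies in $\Hh_{l_m}$ for some $m > n$. By~\eqref{eq:phi star} and
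Lemma~\ref{lem:step}(\ref{it:twice}), the maps $(\varphi_n)_*,\dots,(\varphi_{m-1})_*$ preserve
$\Hh_{l_m}$. So $K_0(A) = \varinjlim\Hh_{l_n}$. By Lemma~\ref{lem:step}(\ref{it:commute}), the $\psi_n$
define an injective homomorphism $\psi : K_0(A) \to G_0$, and $\psi([1_A]) = \mathbf{u}$. By
Lemma~\ref{lem:step}(\ref{it:onto}), each $g$ with $\rho(g) \gg 0$ is the image of the class of a
projection. Such elements generate $G_0$, so $\psi$ is an isomorphism. It also follows that if $e \in A$
is a projection and $a/b > \|\rho\psi([e])\|$ for positive integers $a,b$, then $a[1_A] - b[e]$ is
positive. Hence
\begin{equation}\label{eq:trace bound}
\omega(e) \le \|\rho\psi([e])\| \quad\text{for all } \omega \in T(A).
\end{equation}

\emph{The pairing.} The map $q$ induces surjections $q_n : B_n \to (E' \rtimes \Gamma) \otimes \Kk_n$. For
$b \in A_n$ define a continuous affine function $\Phi_n(b)$ on $\Delta$ by
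\[
\Phi_n(b)(\tau) := s_n(\tau \otimes \Tr)(q_n(b)).
\]
The map $\Phi_n$ is positive and tracial, and $\Phi_n(p_n) = 1 - \delta_n([p_n])$. As
$s_{n+1} = s_n/N_n$, the summand $\theta_{N_n}$ contributes exactly $\Phi_n$ to $\Phi_{n+1}|_{A_n}$. So
$\Phi_m|_{A_n} - \Phi_n$ is a positive map for $m \ge n$, and by~\eqref{eq:defects} its norm is at most
$2^{-n}$. The $\Phi_n$ therefore converge to a unital positive tracial map $\Phi$ on $A$ with
\begin{equation}\label{eq:Phi}
\|\Phi|_{A_n} - \Phi_n\| \le 2^{-n}.
\end{equation}
Let $\Phi^* : \Delta \to T(A)$ be the corresponding continuous affine map.

Let $e \le p_n$ be a diagonal projection. For large $m$ its class at stage $m$ lies in $\Hh_{l_m}$, and
$\rho\psi([e]) - \Phi_m(e) = \delta_m([e])$ lies between $0$ and $\delta_m([p_m])$. Hence
\begin{equation}\label{eq:pairing}
\Phi(e) = \rho\psi([e]).
\end{equation}
By simplicity the translates of $p$ generate $F_\infty$ as an ideal. So every diagonal projection of
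$F_\infty$ is a sum of projections equivalent to translates of such $e$, and the classes $[e]$ generate
$K_0(A)$. Thus $\Phi^*$ and $\psi$ are compatible with the pairings. It remains to show that $\Phi^*$ is
bijective.

\emph{Traces.} Let $b \in A_1$, and let $b^{(n)} \in A_n$ be its image under the composite of the summands
$\theta_{N_1},\dots,\theta_{N_{n-1}}$ alone. Then $\Phi_n(b^{(n)}) = \Phi_1(b)$, so
$\Phi(b^{(n)}) \to \Phi_1(b)$ by~\eqref{eq:Phi}. Since $q_1(A_1) = E' \rtimes \Gamma$, the functions
$\Phi_1(b)$ separate the points of $\Delta$. So $\Phi^*$ is injective.

Now let $\omega \in T(A)$ and fix $n$. The ideal $A_n \cap \ker q_n$ has an increasing approximate
identity of diagonal projections $e \le p_n$, obtained by cutting down the units of the finite stages of
$J \otimes \Kk_n$. These satisfy $\Phi_n(e) = 0$. So $\omega(e) \le 2^{-n}$ by \eqref{eq:trace bound},
\eqref{eq:Phi} and~\eqref{eq:pairing}. Hence $\omega|_{A_n} = \omega' + \omega''$ for positive traces such
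that $\|\omega'\| \le 2^{-n}$ and $\omega''$ factors through $q_n(A_n)$. The latter algebra is a full
corner of $(E' \rtimes \Gamma) \otimes \Kk_n$. So $\omega''$ is proportional to $\Phi_n(\cdot)(\tau)$ for
some $\tau \in \Delta$. Both of these functionals have norm in $[1 - 2^{-n},1]$. Therefore $\omega$ and
$\Phi^*(\tau)$ differ on $A_n$ by at most $3 \cdot 2^{-n}$ in norm. Since $n$ is arbitrary and
$\Phi^*(\Delta)$ is compact, $\omega \in \Phi^*(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity follows from Remark~\ref{rmk:Morita} and Propositions \ref{prp:R1}, \ref{prp:R2}
and~\ref{prp:R3}.

Suppose that (R1)--(R3) hold and that $k \ge 2$. By (R2) and Theorem~\ref{thm:trace model}, $T(A)$ is
equivariantly isomorphic to $T(E' \rtimes \Gamma)$ for a unital untwisted system $E'$. By (R1), (R3) and
Theorem~\ref{thm:realise}, there is a $k$-graph $\Lambda$ such that $C^*(\Lambda)$ is simple and some
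corner $s_vC^*(\Lambda)s_v$ is classifiable with the same invariant as $A$. The classification theorem
shows that this corner is isomorphic to $A$.

If $k = 1$, then $K_1(A) = 0$, and $K_0(A)$ is torsion-free with dense image in $\Aff(T(A))$. By
\cite{EHS}, $A$ has the invariant of a simple infinite-dimensional AF algebra, and so is AF. Now apply
Proposition~\ref{prp:graph} with $\Gamma = \{0\}$ and $p = 1$.
\end{proof}

\section{Examples and twisted \texorpdfstring{$k$}{k}-graph \texorpdfstring{$C^*$}{C*}-algebras}\label{sec:examples}

We first consider the two extreme cases of Theorem~\ref{thm:main}, in which the action on the extreme
traces is trivial or transitive.

\begin{cor}\label{cor:RR0}
Every stably finite classifiable $C^*$-algebra of real rank zero is Morita equivalent to a $3$-graph
algebra. It is Morita equivalent to a $2$-graph algebra if and only if its $K_1$-group is torsion-free.
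\end{cor}
\begin{proof}
The trivial action satisfies (R1) and, by Remark~\ref{rmk:tame}, also (R2).
\end{proof}

In particular the simple noncommutative tori, which are modelled in \cite{KPS3} by twisted graphs of
arbitrarily large rank, are all Morita equivalent to untwisted $2$-graph algebras. Without real rank zero,
however, no fixed rank is enough.

\begin{cor}\label{cor:hierarchy}
Let $A$ be classifiable with $K_0(A) = \QQ$, $K_1(A) = 0$ and $T(A) = \Prob(Z)$ for a compact metrisable
space $Z$. Then $A$ is Morita equivalent to a $k$-graph algebra if and only if $Z$ is homeomorphic to
$\TT^j$ for some $j$ with $0 \le j < k$. For every $k$ there is a simple $(k+1)$-graph algebra which is not
Morita equivalent to any twisted or untwisted $k$-graph algebra.
\end{cor}
\begin{proof}
The range of $\rho_A$ is dense in the constants. So (R1) says that $\TT^{k-1}$ acts transitively on $Z$,
which is possible exactly when $Z \cong \TT^j$ with $j < k$. Any one point is then a tame section. For the
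last statement, apply Theorem~\ref{thm:realise} with $\Gamma = \ZZ^k$, $E' = \CC$, $G_0 = \QQ$ and
$G_1 = 0$. This gives a $(k+1)$-graph algebra with $Z = \TT^k$. By Proposition~\ref{prp:R1} and
Remark~\ref{rmk:Morita}, it is not Morita equivalent to a twisted $k$-graph algebra.
\end{proof}

We can now say when a twist can be removed.

\begin{thm}\label{thm:untwist}
Let $\Lambda$ be a $k$-graph and $c$ a cocycle such that $C^*(\Lambda,c)$ is Morita equivalent to a stably
finite classifiable $C^*$-algebra $A$. Then $C^*(\Lambda,c)$ is Morita equivalent to an untwisted
$k$-graph algebra if and only if some action of $\TT^{k-1}$ on $T(A)$ satisfying \textup{(R1)} has a tame
section. This is always so if $A$ has a unique trace. On the other hand, there are examples with $k = 2$
in which $C^*(\Lambda,c)$ is not Morita equivalent to an untwisted higher-rank graph algebra of any rank.
\end{thm}
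\begin{proof}
By Proposition~\ref{prp:R3}, $A$ satisfies (R3), so the first statement follows from
Theorem~\ref{thm:main}. By Proposition~\ref{prp:R1}, some action satisfies (R1). If $T(A)$ is a point, that
action has a tame section. The last statement is proved by either of the following examples.
\end{proof}

\begin{example}\label{ex:Hopf}
Let $\TT$ act on $S^3 \subseteq \CC^2$ by scalar multiplication, with quotient $S^2$. Let $G_0$ be a
countable dense subgroup of $C(S^2,\RR)$ containing $1$. By Remark~\ref{rmk:twisted model} and
Theorem~\ref{thm:realise}, there is a simple twisted $2$-graph algebra with a classifiable corner $A$ such
that $T(A) = \Prob(S^3)$, $K_0(A) = G_0$ and $K_1(A) = 0$, with the natural pairing.

Suppose that a torus of any dimension acts on $T(A)$ and that (R1) holds. By Remark~\ref{rmk:Morita}, its
orbits in $S^3$ are the Hopf circles. By Remark~\ref{rmk:tame}, a tame section would give a continuous right
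inverse for the Hopf map $S^3 \to S^2$. There is none, because $H_2(S^3) = 0$ and $H_2(S^2) \ne 0$. So $A$
is not Morita equivalent to an untwisted higher-rank graph algebra.
\end{example}

In our second example there are only countably many orbits, and the obstruction comes from the form of the
limits in~\eqref{eq:tame}.

\begin{example}\label{ex:atoms}
Let $E'$ be the algebra of sequences $(x_j)$ in $M_6(\CC)$ which converge to a scalar $x_\infty$. Let $\ZZ$
act on each coordinate by conjugation by $w = \diag(1,1,1,i,i,-1)$. This is a system with phases $\TT$. The
extreme traces of $E' \rtimes \ZZ$ are
\[
\tau_{j,z}(xu_n) = \tfrac16z^n\Tr(x_jw^n) \quad\text{and}\quad \tau_{\infty,z}(xu_n) = z^nx_\infty,
\]
for $j \in \NN$ and $z \in \TT$. The orbits of the dual action are the circles
$O_j = \{\tau_{j,z} : z \in \TT\}$ for $j \le \infty$. Take for $G_0$ a countable dense group of invariant
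functions containing $1$, and let $G_1 = 0$. Theorem~\ref{thm:realise} gives a simple twisted $2$-graph
algebra with a classifiable corner $A$ which has this trace simplex.

Suppose that a torus $G$ acts on $T(A)$, that (R1) holds, and that $\Sigma$ is a tame section. By
Remark~\ref{rmk:Morita} the orbits are again the $O_j$. Write $\Sigma \cap O_j = \{\tau_{j,z_j}\}$, and pass
to a subsequence of the finite $j$ along which $z_j \to z$. Then $\overline{\Sigma}$ contains
\[
\tau = \tfrac12\tau_{\infty,z} + \tfrac13\tau_{\infty,iz} + \tfrac16\tau_{\infty,-z}.
\]
Use the point of $\Sigma \cap O_\infty$ to identify $O_\infty$ with a quotient group of $G$. This group is a
torus homeomorphic to a circle, so it is isomorphic to $\TT$. By~\eqref{eq:tame}, the boundary measure of
$\tau$ is a mixture of Haar measures of closed subgroups of $O_\infty$. It is therefore invariant under
inversion. Its three atoms have different masses, so each is fixed by inversion. But inversion in $\TT$ has
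only two fixed points. This contradiction shows that $A$ is not Morita equivalent to an untwisted
higher-rank graph algebra.
\end{example}

\end{document}
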